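# Approximate String Matching with Both Endpoints: A Cubic Algorithm and a $k^{11/4}$ Lower Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ and $Q$ be strings of lengths $m$ and $n$, and call a substring of $Q$ a *match* if its edit distance to $P$ is at most $k$. The fastest known algorithms locate one endpoint of each match. We study the problem of finding the matches themselves. We give a randomized algorithm that computes a representation of all matches and their distances in time
$$\tilde O(n+k^3\cdot n/m).$$
This answers a question of Charalampopoulos, Kociumaka, and Wellnitz. We also show that, unless the Strong Exponential Time Hypothesis fails, the exponent $3$ cannot be reduced below $11/4$. The lower bound holds for a constant alphabet, and even for deciding whether some window of length $m$ is a match. Previously, the exponent was only known to be at least $2$.

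## 1 Introduction

The *edit distance* $\mathrm{ed}(X,Y)$ is the least number of single-letter insertions, deletions, and substitutions that turn $X$ into $Y$. Given a pattern $P$ of length $m$, a text $Q$ of length $n$, and a threshold $k$ with $1\le k<m\le n$, a *match* is a substring $Q[i,j]$ with $\mathrm{ed}(P,Q[i,j])\le k$.

Most work on approximate string matching concerns the *one-endpoint problem*, which asks only where matches end or, symmetrically, where they start. Sellers [15] solved it in time $O(nm)$, and Landau and Vishkin [14] in time $O(nk)$. Bille [3] removed an almost logarithmic factor from the latter bound for short patterns.

For small $k$, the known bounds take the form $\tilde O(n+k^c\cdot n/m)$, and the main question is the value of $c$. Cole and Hariharan [9] obtained $c=4$ and conjectured $c=3$. Charalampopoulos, Kociumaka, and Wellnitz [6, 7] reached $c=3.5$, and Kociumaka [12] recently reached $c=3$. The best published lower bound that we know of is $c\ge2$. It comes from the hardness of a single edit distance computation [2, 7]. Lower bounds that are superquadratic in $k$ are known for weighted edits [4].

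One endpoint does not determine a match. For instance, it does not tell us which windows $Q[i,i+m-1]$ are matches, which is the usual question under the Hamming distance. Landau, Myers, and Schmidt [13] showed how to find all matches in time $O(nk)$. The authors of [7] posed as an open problem whether all matches can be reported, in suitable batches, within their $k^{3.5}$ bound. They expected the $k^4$ algorithm of [6] to generalize, but not the faster one.

We work on a word RAM with logarithmic word size and a polynomially bounded integer alphabet. The notation $\tilde O$ hides factors polylogarithmic in $n$.

### 1.1 Results

The *Formula-SAT hypothesis* states that there is no $\epsilon>0$ for which satisfiability of De Morgan formulas with $v$ variables and size $2^{o(v)}$ can be decided in randomized time $O(2^{(1-\epsilon)v})$. It is implied by the randomized Strong Exponential Time Hypothesis (see [1]).

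**Theorem 1.** *Consider a pattern $P$ of length $m$, a text $Q$ of length $n$, and a threshold $k$.*

*(i) In time $\tilde O(n+k^3\cdot n/m)$ we can build a data structure that returns $\min(\mathrm{ed}(P,Q[i,j]),k+1)$ for any $i\le j$ in time $\tilde O(1)$, and that lists all matches in time $\tilde O(1)$ each. With high probability, all of its answers are correct.*

*(ii) Under the Formula-SAT hypothesis, there is no $\epsilon>0$ for which the existence of a match of length $m$ can be decided in time $O(n+k^{11/4-\epsilon}\cdot n/m)$. This holds for an alphabet of size $7$ and $k=m^{2/5\pm o(1)}$.*

The optimal exponent for finding all matches therefore lies between $2.75$ and $3$. The problem has a near-linear algorithm for $k\le m^{1/3}$, and conditionally has none at $k\approx m^{2/5}$.

We do not close the remaining gap. The lower bound uses the constraint on the length of the match, and we do not claim it for the one-endpoint problem.

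### 1.2 Techniques

Both results concern strings that are close to periodic. The alignment graph of such strings contains cheap parallel paths, which we call *tracks* (they are called rails in [12]). The difficulty lies in alignments that move between tracks.

The algorithm uses the framework of [7], which writes distances as products of Monge matrices and maintains the products as the pattern slides along the text. From Kociumaka [12] we take the idea of replacing each long periodic stretch by one fixed matrix. The short stretches are too numerous to multiply. We observe that after such a stretch, the distances from a single source zigzag only a few times per track and recent error. We can therefore propagate them in run-length encoded form, in the spirit of algorithms for run-length encoded strings [8]. Random sampling shows that a few sources suffice for all pairs of endpoints.

Reductions from formulas to edit distance are due to Abboud et al. [1]. Ours works differently. An alignment that moves from one track to the next follows a greedy matching, and we make this matching execute a program. There are about $k^{5/2}$ places where it can leave a track, and from each it evaluates the formula on $k^{1/4}$ assignments. The period is too short to hold a gadget for every relative shift of $P$ and $Q$. The program therefore first delays itself, by an amount that records the low-order bits of the shift. It then reads the low-order and high-order bits separately.

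### 1.3 Outline

Section 2 collects the known tools. Section 3 reduces the search for all matches to matrix products, and Section 4 evaluates these products. Section 5 reduces satisfiability to a simple machine, Section 6 implements the machine with strings, and Section 7 completes the lower bound.

## 2 Preliminaries

### 2.1 Strings and Alignments

We write $X(i,j]$ for $X[i+1,j]$ and $R^\infty$ for the two-sided infinite repetition of $R$. A string $R$ is *primitive* if it is not a power of a shorter string. In that case it occurs in $R^\infty$ only at multiples of $|R|$.

The *indel distance* $\delta(X,Y)$ allows only insertions and deletions. If we put the same fresh letter before every letter of $X$ and $Y$, the resulting strings have indel distance $2\,\mathrm{ed}(X,Y)$ [16].

The *alignment graph* of $X$ and $Y$ has vertices $(i,j)$ for $0\le i\le|X|$ and $0\le j\le|Y|$. Steps down, right, and left cost $1$. There is a free step from $(i-1,j-1)$ to $(i,j)$ if $X[i]=Y[j]$. Let $D_{X,Y}(x,y)$ be the distance from $(0,x)$ to $(|X|,y)$. It equals $\delta(X,Y(x,y])$ if $x\le y$, and $|X|+x-y$ otherwise.

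### 2.2 Distance Matrices

All matrix products are $(\min,+)$-products. A matrix $A$ is *Monge* if all the numbers
$$A(x,y+1)+A(x+1,y)-A(x,y)-A(x+1,y+1)$$
are nonnegative. The nonzero ones form its *core*. We store a Monge matrix by its first row, first column, and core. A range counting structure then gives access to any entry in time $\tilde O(1)$.

An integer vector or Monge matrix is *unit* if adjacent entries differ by exactly $1$. The matrix $D_{X,Y}$ is unit [16]. Products of unit matrices are unit, since the Monge property, the bound on differences, and the parity pattern are all preserved. A submatrix of a $\Delta\times\Delta$ unit matrix has a core of size $O(\Delta)$, because the displayed numbers telescope.

**Lemma 1.** *(i) (Gawrychowski et al. [10]) The product of two Monge matrices with dimensions and core sizes $O(\Delta)$ has a core of size $O(\Delta)$ and can be computed in time $\tilde O(\Delta)$.*

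*(ii) (Charalampopoulos et al. [5]) The matrix $D_{X,Y}$ can be maintained under single-letter edits of $X$ and $Y$ in time $\tilde O(|X|+|Y|)$ per edit.*

A *run* of a unit vector is a maximal interval on which it is monotone. We store vectors by their runs.

**Lemma 2.** *Let $h$ be a unit vector with $t$ runs and $A$ a unit matrix. After $\tilde O(t)$ time, we can access any entry of $hA$ in time $\tilde O(1)$ and list the runs of $hA$ in time $\tilde O(1)$ each.*

*Proof.* Moving $x$ downhill in $h$ cannot increase $h(x)+A(x,y)$, so only the $O(t)$ local minima of $h$ matter. By the Monge property, the difference of any two rows of $A$ is monotone. A stack and binary search therefore give the lower envelope of the relevant rows.

The vector $hA$ is unit. It is monotone on an interval exactly when its values at the two ends differ by the length of the interval. Hence each run can be found by binary search. ∎

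### 2.3 Algorithms for Approximate String Matching

**Lemma 3 (Landau et al. [13]).** *After $\tilde O(n)$ preprocessing, all matches that start in a given interval of $k$ positions can be found, with their distances, in time $O(k^2)$.*

This proves Theorem 1(i) when $k>m/8$. Otherwise, we cover $Q$ by $O(n/m)$ substrings of length at most $3m/2$ such that each match lies in one of them. We may thus assume $n\le3m/2$ and aim for time $\tilde O(m+k^3)$.

**Lemma 4 ([6, 12]).** *For $n\le 3m/2$, in time $\tilde O(m+k^3)$ we can find one of the following.*

*(a) $O(k)$ intervals of $k$ positions that contain the starts of all matches.*

*(b) A primitive string $R$ with $|R|\le m/(128k)$, a substring $Q'$ of $Q$ that contains all matches, and alignments of $P$ and $Q'$ with substrings of $R^\infty$, of costs at most $2k$ and $10k$.*

The dichotomy and the objects in (b) come from the pattern analysis of [6]. We have extended their $Q'$ by $2k$ letters, so that it contains every end of every match. In case (a), the algorithm of [12] computes the starts.

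Lemma 3 handles case (a) in time $O(k^3)$, so only case (b) remains.

## 3 From Matches to Matrix Products

We replace $Q$ by $Q'$ and pass to the indel distance as in Section 2.1. This doubles all lengths and costs and keeps $R$ primitive. Let $r=|R|$. Let $\kappa=26k$, which bounds the sum of the threshold and the costs of the two alignments.

### 3.1 Blocks

Rotate $R$ so that $P$ is aligned with a substring of $R^\infty$ starting at position $0$. Extend $Q$ periodically by $O(m)$ letters on both sides. For a position $z$ of $R^\infty$, let $a(z)$ and $c(z)$ be positions of $P$ and $Q$ that the alignments pair with $z$.

We cut $R^\infty$ into *blocks* of length $b$, cut the blocks into *segments*, and fix a *margin* $f$.

- If $r\le100\kappa$, let $b$ be the least multiple of $r$ with $b\ge\kappa$. Each block is one segment, and $f=4b$.
- If $r>100\kappa$, let $b=r$. All blocks are cut in the same way into segments with lengths in $[\kappa,2\kappa]$, and $f=4\kappa$.

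We add $O(k)$ edits at the end of the alignment of $P$ so that it ends at a segment boundary. We take $a=0$ at its start and $a=|P|$ at its end. The last block of $P$ may be incomplete.

Fix an integer *shift* $s$. The *interface* at a segment boundary $z$ consists of the vertices $(a(z),\,c(z+sb)+x)$ with $|x|\le f$. We call $x$ the *offset*. Offsets divisible by $r$ are *tracks*, and there are $\rho=O(1+k/r)$ of them.

**Lemma 5.** *An optimal path of any match passes through all interfaces of some shift.*

*Proof.* The alignment of $P$ covers more than $100k$ copies of $R$. One of them is untouched by all edits of the path and of the two alignments. Since $R$ is primitive, the path matches this copy to a copy in $Q$ whose position in $R^\infty$ is larger by a multiple $t$ of $r$.

Take $s=\lfloor t/b\rfloor$. At every segment boundary, the offset of the path is within $\kappa$ of $t-sb$. At the last boundary, we must add at most one segment length. In both cases the offset is at most $f$ in absolute value. ∎

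For the segment $(z,z']$, let $X=P(a(z),a(z')]$ and $Y=Q(c(z+sb)-f,\;c(z'+sb)+f]$. The distances between the two interfaces form a unit submatrix of $D_{X,Y}$. Let $M_{i,j}$ be the product of these matrices over block $i$ of $P$ and block $j=i+s$ of $Q$. Let $M$ be the same product for exactly periodic strings.

Every entry of $\prod_iM_{i,i+s}$ is the length of a path in the alignment graph. By Lemma 5, the distance of every match occurs in such a product. There are $O(m/b)$ shifts to consider.

### 3.2 Preprocessing

The two alignments give edits that turn the periodic versions of $X$ and $Y$ into $X$ and $Y$. Let $e_i$ and $e'_j$ count these edits over the segments of block $i$ of $P$ and block $j$ of $Q$, respectively. An edit of either alignment affects $O(1)$ segments, and it changes each matrix entry by $O(1)$. Hence
$$\sum_ie_i+\sum_je'_j=O(k),\qquad \|M_{i,j}-M\|_\infty=O(e_i+e'_j)\ \text{ for complete blocks.}\tag{1}$$

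For each segment of a block, we initialize the structure of Lemma 1(ii) with the periodic strings. We keep the product of their matrices in a balanced tree. This takes time $\tilde O(bk)=\tilde O(m+k^2)$.

We obtain $M_{i,j}$ by performing $e_i+e'_j$ edits, reading the product, and undoing the edits. Only $O(k)$ blocks of each string differ from the periodic block. By (1), all distinct matrices $M_{i,j}$ are computed with $O(k^2)$ edits, in time $\tilde O(k^3)$.

### 3.3 Periodic Stretches

Let $\mu=\lceil r^2/b\rceil$ if $r\le100\kappa$, and $\mu=2f$ otherwise. In both cases $\mu=O(k)$. We precompute $M,M^2,\dots,M^\mu$.

**Lemma 6.** *For $p\ge\mu$ we have $M^p(x,y)=\min_t(|x-t|+|t-y|)$, where $t$ ranges over the tracks. If $x$ or $y$ is a track, this holds for all $p\ge1$.*

*Proof.* A path can move horizontally to $t$, follow this track for free, and move horizontally to $y$. This proves the upper bound. Each paid step changes the offset by one, which proves the second claim.

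A path that visits a multiple $t$ of $r$ costs at least $|x-t|+|t-y|$. Multiples outside $[-f,f]$ do not help, since either $r$ divides $f$ or $r>2f$.

A path that avoids all multiples of $r$ pays at least once in every $r$ rows, since $R$ is primitive. Its cost is thus at least $pb/r$. If $r\le100\kappa$, this is at least $r$. Also, $x$ and $y$ then lie between two consecutive tracks, so the minimum is at most $r$. If $r>100\kappa$, the cost is at least $2f\ge|x|+|y|$. ∎

## 4 Evaluating the Products

If $P$ has $O(k)$ blocks, there are $O(k)$ shifts, and we compute all products directly in time $\tilde O(k^3)$. So assume that $P$ has at least $Ck$ blocks, for a sufficiently large constant $C$.

Fix a block boundary of $P$, called the *cut*. We show how to compute, for every shift, the distances from the tracks at the cut to the last interface. The distances from the first interface to the cut are computed in the same way, using the transposed matrices in reverse order.

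### 4.1 Groups and Gaps

A block of $P$ after the cut is *special* if $e_i>0$ or if it is the first or last such block. A block of $Q$ is special if $e'_j>0$. For a shift $s$, position $i$ has type P, Q, or PQ according to which of block $i$ of $P$ and block $i+s$ of $Q$ are special. It is *plain* if neither is.

A *group* is either one position of type PQ, or a maximal sequence of non-plain positions that all have type P or all have type Q, together with the plain positions between them. The *gap* between two consecutive groups consists of zero or more plain positions. It is *short* if it has fewer than $\mu$. By Lemma 6, every other gap has the matrix $M^\mu$.

The matrix $G$ of a group of type P is a range product of the blocks of $P$ against periodic blocks, and similarly for type Q. Two static balanced trees, built in time $\tilde O(km/b)=\tilde O(m)$, return any such product in time $\tilde O(k)$.

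We process the shifts in increasing order. We maintain a balanced tree with one leaf $GM^\mu$ for each group, in which every node stores the product of its leaves. The sequence of groups changes only when a special block of $P$ starts or stops coinciding with a special block of $Q$. This happens $O(k^2)$ times and affects $O(1)$ groups each time. The total time is $\tilde O(k^3)$.

Between two consecutive short gaps, the true product consists of $O(\log k)$ tree nodes followed by one group. The same holds before the first short gap and after the last.

The *weight* of position $i$ is $e_i+e'_{i+s}$. The weight of a short gap is one plus the total weight of the at most $\mu$ positions directly before it.

**Lemma 7.** *Over all shifts, the short gaps have total weight $O(k^2\mu)$ and can be listed in time $\tilde O(k^2\mu)$.*

*Proof.* The two positions adjacent to a gap include a special block of $P$ and a special block of $Q$. For a short gap, these are at distance at most $\mu$. Each of the $O(k^2)$ pairs of special blocks is this close for $O(\mu)$ shifts. Enumerating these pairs and shifts lists the short gaps and bounds their number.

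A unit of some $e_i$ that is counted for a short gap lies within distance $2\mu$ of a special block of $Q$ adjacent to that gap. A block is adjacent to at most two gaps. So each of the $O(k)$ units is counted $O(k\mu)$ times. The same holds for the units of the $e'_j$. ∎

### 4.2 Propagating Distances

**Lemma 8.** *Consider the vector of distances from a track at the cut to the interface after a complete block. It has $O(\rho(1+E))$ runs, where $E$ is the total weight of the last $\mu$ positions, or of all positions since the cut if there are fewer.*

*Proof.* Replace the matrices of these positions by $M$. By (1), this changes each entry of the vector by $O(E)$. By Lemma 6, the new vector is a minimum of at most $\rho$ functions of the form $h_t+|y-t|$, so it has $O(\rho)$ runs.

On each of these runs, the original unit vector stays within $O(E)$ of a line of slope $\pm1$. It therefore makes only $O(E)$ steps in the opposite direction. ∎

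If $r<\sqrt k$, then $\mu=1$ and there are $O(k^2)$ short gaps in total. We multiply the tree nodes and groups explicitly, in time $\tilde O(k)$ per shift and per short gap.

Now let $r\ge\sqrt k$. For each shift and each track $t$, we start with the vector $|y-t|$. We multiply it by the tree nodes, groups, and short gaps in order, using Lemma 2. For the final vector we do not list the runs.

The product stored in a tree node ends with $M^\mu$, so the vector after it has $O(\rho)$ runs. By Lemma 8, the number of runs at either end of a short gap is $O(\rho)$ times the weight of the gap. By Lemma 7, the total time is
$$\tilde O\bigl(\rho^2(m/b+k^2\mu)\bigr)=\tilde O(m+k^3),$$
since $r\ge\sqrt k$ implies $\rho^2\mu=O(k)$.

For each shift, we now have access to the $\rho$ rows of the product that are indexed by tracks. Their core has size $O(k)$. We find it in time $\tilde O(k)$ by binary search on the monotone differences of consecutive rows.

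### 4.3 The Algorithm

**Theorem 2.** *The data structure of Theorem 1(i) can be built in time $\tilde O(n+k^3\cdot n/m)$.*

*Proof.* Choose $O(\log n)$ independent random cuts. For each cut and shift, multiply the distances from the first interface to the tracks at the cut by the distances from these tracks to the last interface. Store the result. By Lemma 1(i) and the previous subsections, this takes time $\tilde O(m+k^3)$.

A position of $Q$ lies in the first interface of $O(1)$ shifts. A query takes the least corresponding entry of the $O(\log n)$ relevant matrices, halves it, and caps it at $k+1$. Entries are path lengths, so the answer is never too small.

Fix a match, an optimal path, and the shift given by Lemma 5. Only $O(k)$ positions are non-plain or contain a paid step of the path. With probability at least $1/2$, the position after a random cut is neither. The path then matches a whole periodic block, so it crosses the cut on a track, and the stored entry is exact. A union bound over all matches gives correctness with high probability.

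To list the matches, equip each stored matrix with the structure of [11]. After near-linear preprocessing, it finds the minimum of any interval of a row of a Monge matrix in polylogarithmic time. Splitting recursively at minima reports all entries that are at most the threshold, and each match is found $O(\log n)$ times. ∎

## 5 From Satisfiability to a Delay Machine

We now turn to the lower bound. The notation of Sections 3 and 4 is not used again.

Fix an integer $\nu\ge0$ and let $\lambda$ be a large power of two. Let $\Phi$ be a formula of size $\lambda^{o(1)}$ with $(11+\nu)\log\lambda$ variables and with negations only at the variables. We split the variables into five parts and write $\Phi(\alpha,\beta,x_1,x_2,x_3)$, where $0\le\alpha<\lambda^4$, $0\le\beta<\lambda^{4+\nu}$, and $0\le x_1,x_2,x_3<\lambda$.

### 5.1 The Machine

The machine has a *phase* $\varphi\in[0,3\lambda^2]$ and a *delay* $\theta$, initially $0$. It runs in rounds $e=1,\dots,3\lambda$, and in round $e$ it sees assignments $\alpha_e$ and $\beta_e$. In each round it increases $\theta$ by one if a fixed monotone formula $\Psi$ is true. The inputs of $\Psi$ are *atoms* of two kinds.

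- A *P-atom* states that $e\in A$, that $\theta\in S$, and that a given literal is true under $\alpha_e$. Here $S\subseteq[0,3\lambda]$.
- A *Q-atom* states that $e\in A$, that $\theta+\varphi-r(e)\in S$, and that a given literal is true under $\beta_e$. Here $0\le r(e)<\lambda$, and $S$ consists of multiples of $\lambda$ in $[0,4\lambda^2]$.

The set $A$ of rounds is arbitrary, and the literal may be the constant true. Note that $|A|$ and $|S|$ are $O(\lambda)$.

We let $\Psi$ be the disjunction of two formulas. The first is the Q-atom
$$e\in[1,\lambda-1]\cup[2\lambda+1,3\lambda-1]\quad\text{and}\quad\theta+\varphi\equiv e\pmod\lambda.$$
The second is $\Phi$ with each literal replaced by an atom with $A\subseteq[\lambda+1,2\lambda]$. Literals of $\alpha_e$, of $x_1=e\bmod\lambda$, and of $x_2=\theta\bmod\lambda$ become P-atoms. Literals of $\beta_e$ and of $x_3=(\theta+\varphi)/\lambda\bmod\lambda$ become Q-atoms with $r=0$. These are evaluated correctly whenever $\lambda$ divides $\theta+\varphi$.

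The machine *accepts* if $\theta\ge\lambda$ at the end.

**Lemma 9.** *Let $\theta_0=(-\varphi)\bmod\lambda$. The machine accepts if and only if*
$$\Phi\bigl(\alpha_e,\ \beta_e,\ e\bmod\lambda,\ \theta_0,\ (\theta_0+\varphi)/\lambda\bmod\lambda\bigr)$$
*is true for some $e\in[\lambda+1,2\lambda]$.*

*Proof.* The rounds $1,\dots,\lambda-1$ round $\theta+\varphi$ up to a multiple of $\lambda$, so they leave $\theta=\theta_0$. If all the tests fail, $\theta$ never changes again. Otherwise $\theta-\theta_0\in[1,\lambda]$ after round $2\lambda$, and the remaining rounds raise $\theta$ to $\theta_0+\lambda$. ∎

### 5.2 Evaluating a Round

An *instruction* acts on a counter $h$. It has the form "if $h=t$ and a given atom is true, increase $h$ by one". Using an atom that is always true, we also have unconditional instructions.

**Lemma 10.** *There are a list of $\lambda^{o(1)}$ instructions and a number $w=\lambda^{o(1)}$ such that the list takes $h=0$ to $w+1$ if $\Psi$ is true and to $w$ otherwise.*

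*Proof.* For each subformula $\Psi'$ and all $t\le t_{\max}$, we construct a list that maps every $h\in[0,t_{\max}]$ to $h+w'+[h=t\wedge\Psi']$. Here $w'$ is the number of conjunctions in $\Psi'$.

An atom needs one instruction. For $\Psi_1\vee\Psi_2$, run the list of $\Psi_1$ at $t$ and then the list of $\Psi_2$ at $t+w_1$. For $\Psi_1\wedge\Psi_2$, proceed in three steps.

1. Unconditionally increase all values above $t$, from the largest down.
2. Run the list of $\Psi_1$ at $t$ and the list of $\Psi_2$ at $t+w_1+1$. The value $t$ becomes $t+w_1+w_2+i$, where $i\le2$, and $i=2$ exactly if both subformulas are true.
3. Unconditionally increase all values up to $t+w_1+w_2$, from the largest down.

All values stay within $O(|\Psi|)$, so there are $O(|\Psi|^2)$ instructions. ∎

Let $F\ge6$ be the number of instructions, and let $t_f$ be the value tested by instruction $f$. Choose $W=\lambda^{o(1)}$ larger than $w+1$ and all $t_f$.

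## 6 Implementing the Machine with Strings

### 6.1 Units

The alphabet is $\{0,1,2,\mathtt a,\mathtt b,\mathtt !,\#\}$. The *unit* of a word $v$ is the string $\mathtt a\,v\,\mathtt b\,(012)^c$, where $c=O(\log\lambda)$ bounds the length of all words. Let $\langle\cdot\rangle$ be a binary encoding of a fixed length $\ell=O(\log\lambda)$. We use the following units.

- The *plain* unit has the word $0$.
- *Row* $i$ of family $f$ has the word $0\langle f\rangle2\langle i\rangle2$.
- *Column* $i$ of family $f$ has the word $0\langle f\rangle2(01)^\ell2\langle i\rangle$.
- *Guard* $i$ has the word $0\langle0\rangle2\langle i\rangle2$. Families are numbered from $1$.

Rows, columns, and guards are *special*. The plain word is a subsequence of every word above. A special word is a subsequence of a different word exactly when the first is a row and the second is a column of the same family.

Suppose that we greedily match a unit with word $v$ as a subsequence of a sequence of units, the first of which has word $v'$. If $v$ is a subsequence of $v'$, we use up exactly one unit. Otherwise, we finish $v$ inside $(012)^c$, find $\mathtt b$ in the next unit, and use up exactly two units. A row that is matched inside a column is called a *hit*.

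### 6.2 The Period

Both strings are obtained by editing a power of one string $B$, whose copies we call *periods*. A *slot* consists of $g=100\lambda^2$ periods. A *round* consists of the slots $0,\dots,F+1$, so it has $G=(F+2)g$ periods. Let $y_0$ be the length of the plain unit, and put
$$L=100(F+W),\qquad\Lambda=\lambda L^2+1,\qquad J=2WFy_0+2,\qquad E=3\lambda+2.$$
The string $B$ has
$$q=EG\Lambda+(E+1)J-2WFE-3\lambda w-\lambda\Lambda$$
units, of which $\Lambda$ are special and pairwise distinct. Thus $J=\lambda^{o(1)}$, $\Lambda=\lambda^{1+o(1)}$, $G=\lambda^{2+o(1)}$, and both $q$ and $|B|$ are $\lambda^{4+o(1)}$.

For $1\le e\le3\lambda$ and $1\le f\le F+1$, define
$$\Gamma(e,f)=(eG+fg)\Lambda+(e+1)J-2W(eF+f-1)-(e-1)w.$$
Suppose that the atom of instruction $f$ has parameters $A$, $S$, and $r$, with $r=0$ for a P-atom. Let
$$U_f=\{\Gamma(e,f)-W-t_f-r(e)\Lambda: e\in A\},\qquad V_f=\{(g/2-x)\Lambda:x\in S\}.$$
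For the last slot, let
$$U_{F+1}=\{\Gamma(e,F+1)+g\Lambda/4-w+i(\Lambda-1):1\le e\le3\lambda,\ 1\le i\le L\},$$
$$V_{F+1}=\{iL(\Lambda-1):0\le i<\lambda L\}.$$
The elements of the sumsets $U_f+V_f$ are called *triggers*. Family $f$ has a column for each element of $U_f$ and a row for each element of $V_f$. This gives at most $\Lambda/4$ rows and columns. The other special units are guards.

The string $B$ begins with $2W+1$ plain units, a block of guards, $J$ plain units called the *marker zone*, and a second block of guards. Each block has at least $\Lambda/4$ guards.

For a row at index $x$, let $\pi(x)$ be the number of special units between the marker zone and $x$. Given offsets $o_f$, we place the row for $v\in V_f$ so that $x+\pi(x)=o_f-v$. We place the column for $u\in U_f$ at index $y=o_f+u$. Then
$$y-x-\pi(x)=u+v.\tag{2}$$
All remaining units are plain.

Such a placement exists if the numbers $o_f+u$ are distinct and the numbers $o_f-v$ differ pairwise by at least $2$. We choose the $o_f\in[2g\Lambda,3g\Lambda]$ one at a time. Each choice must avoid at most $3\Lambda^2<g\Lambda$ values. The rows then follow the guards, the columns follow the rows, and all indices are below $q$.

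### 6.3 The Pattern and the Text

Put
$$N=\lceil1.5|B|\rceil,\qquad K=NJ,\qquad M=(E+1)J,\qquad k=2K-M+\lambda^2-1,\qquad N_0=\lceil k/G\rceil+3.$$
We start with $N+2N_0$ rounds for $P$ and $N+2N_0+\lambda^{4+\nu}+2$ rounds for $Q$. Rounds and periods are numbered from $0$. Round $i$ of $P$ carries the assignment $\alpha=i\bmod\lambda^4$, and round $i$ of $Q$ carries $\beta=i\bmod\lambda^{4+\nu}$. We make three kinds of changes.

**Data.** If instruction $f$ has a P-atom, we delete plain units in slot $f$ of every round of $P$. If the literal is true in that round, we delete $W$ units from the beginning of each of the periods $g/2$ and $g/2+1$ of the slot. Otherwise we delete $2W$ units from the beginning of period $g/2+1$. If the instruction has a Q-atom, we insert plain units into $Q$ by the same rule.

**Markers.** In the first period of each of the middle $N$ rounds of $P$, we insert $\#$ after every unit of the marker zone. These $J$ letters form a *marker*. In total, $P$ has $K$ letters $\#$.

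**Signals.** In the periods $\lambda^2,\dots,2\lambda^2-1$ of $P$, we change the word of the first unit from $0$ to $\mathtt !$. In period $3\lambda^2$ of every round of $Q$, we change that word from $0$ to $0\mathtt !$.

Apart from markers, a round of $Q$ is longer than a round of $P$ by exactly $J-1$ letters. We have
$$k=\lambda^{4+o(1)},\qquad m=\lambda^{10+o(1)},\qquad n=\lambda^{10+\nu+o(1)},\qquad N_0J=\lambda^{2+o(1)}.\tag{3}$$

### 6.4 Changing Tracks

On *track* $\tau$, the *counterpart* of a unit in period $u$ of $P$ is the same unit of $B$ in period $u+\tau$ of $Q$. A *span* is a substring of $P$ that begins with the marker zone of some marked round $i$ and ends with the marker of round $i+E$. It contains $M$ letters $\#$.

Consider the part of $Q$ that begins at the counterpart on track $\tau$ of the first unit of a span. Let it end just before the counterpart on track $\tau+1$ of the unit following the span. The span *fits at* $\tau$ if it is a subsequence of this part, where $\#$ may stand for any letter.

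**Lemma 11.** *Let $\tau=tG+\varphi$ with $0\le\varphi\le3\lambda^2$. The span that starts in round $i$ fits at $\tau$ if and only if the machine accepts with phase $\varphi$, $\alpha_e=(i+e)\bmod\lambda^4$, and $\beta_e=(i+e+t)\bmod\lambda^{4+\nu}$.*

*Proof.* We match the span greedily. The *lead* is the number of units by which the next unused unit of $Q$ is ahead of the counterpart on track $\tau$ of the next unit of $P$. The span fits if and only if the final lead is at most $q$.

The lead starts at $0$ and changes as follows.

- A letter $\#$ takes the next $\mathtt a$ and so wastes a unit. This adds one.
- A deleted or inserted data unit subtracts one.
- While the lead is strictly between $0$ and $q$, a special unit cannot meet its own copy. It therefore adds one, unless it is a hit.

Number the periods of the span from $0$. Let $C(u)$ be the lead just after the marker zone of period $u$. If no hit has yet occurred in that period, the lead at row $x$ is $C(u)+\pi(x)$. The row meets column $y$ if this lead is $y-x$. By (2), a hit occurs in period $u$ exactly if $C(u)$ is a trigger. Distinct triggers differ by at least $\Lambda-1$, so there is no second hit in the same period.

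We show by induction that $(e-1)w+\theta\Lambda$ hits occur before round $e\ge1$ of the span, where $\theta$ is the delay of the machine. The induction also gives $|C(u)-u\Lambda|\le\lambda^{2+o(1)}<g\Lambda/20$. Hence the lead stays strictly between $0$ and $q$ from the first marker until the last $g/4$ periods. The triggers defined for a slot starting at period $u_0$ lie in $[(u_0+g/6)\Lambda,(u_0+2g/3)\Lambda]$, so they can be met only in that slot.

Consider period $p$ of slot $f$ of round $e$. Let $h$ be the number of hits so far in this round, and let $d\in\{0,W,2W\}$ be the number of data units passed so far in this slot. Then
$$C=\Gamma(e,f)+(p-\theta)\Lambda-d-h.\tag{4}$$

First let $f\le F$. We have $h,t_f<W$ and $3W<\Lambda$. Thus (4) is a trigger if and only if
$$e\in A,\qquad d=W,\qquad h=t_f,\qquad g/2-p+\theta-r(e)\in S.$$
The value $d=W$ occurs exactly when the literal is true. It then occurs in one period, namely $p=g/2$ for a P-atom and $p=g/2-\varphi$ for a Q-atom. So slot $f$ executes instruction $f$. By Lemma 10, we have $h=w+[\Psi]$ after slot $F$.

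The triggers of slot $F+1$ are
$$\Gamma(e,F+1)+(g/4+j)\Lambda-(w+j),\qquad 1\le j\le\Lambda-1.$$
If $h=w$, none of them is congruent to (4) modulo $\Lambda$. If $h=w+1$, they are all met, in consecutive periods, and $h$ becomes $w+\Lambda$. This completes the induction.

There are no triggers or data units in the last $g/4$ periods. If the lead does not reach $q$ before the end of the span, its final value is
$$EG\Lambda+(E+1)J-2WFE-3\lambda w-\theta\Lambda=q+(\lambda-\theta)\Lambda.$$
For $\theta\ge\lambda$ this is at most $q$, and the span fits. For $\theta<\lambda$, the lead reaches $q$ before the last marker, because $J<\Lambda$. It cannot decrease afterwards, and the marker pushes it above $q$. ∎

## 7 The Reduction

An alignment of two strings of equal length has as many insertions as deletions. Therefore, for a window of length $m$,
$$\text{cost}=(\text{number of unmatched letters of }P)+(\text{number of deleted letters of }P).\tag{5}$$
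A letter $\#$ thus costs $2$ if it is deleted and $1$ if it is substituted.

### 7.1 Satisfiable Formulas

**Lemma 12.** *If $\Phi$ is satisfiable, there is a match of length $m$.*

*Proof.* Let $(\alpha,\beta,x_1,x_2,x_3)$ satisfy $\Phi$. Choose $e\in[\lambda+1,2\lambda]$ and $\varphi\in(\lambda^2,2\lambda^2]$ so that the last three arguments in Lemma 9 are $x_1,x_2,x_3$. Since $N>\lambda^4+E$, some span starts in a round $i$ with $i+e\equiv\alpha\pmod{\lambda^4}$. Choose $t<\lambda^{4+\nu}$ with $i+e+t\equiv\beta\pmod{\lambda^{4+\nu}}$. By Lemmas 9 and 11, the span fits at $\tau=tG+\varphi$.

Before the span, align every unit with its counterpart on track $\tau$. After the span, use track $\tau+1$. Substitute the $M$ letters $\#$ in the span and delete all the others. One letter $\mathtt !$ is matched, and the other $\lambda^2-1$ are substituted.

This alignment uses
$$m-K+(J-1)(N+O(N_0))+|B|=m-N+|B|+O(N_0J)\le m$$
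letters of $Q$. We complete it to a window of length $m$ by insertions. By (5), the cost is $(K+\lambda^2-1)+(K-M)=k$. ∎

### 7.2 Arbitrary Alignments

Fix an alignment of cost at most $k$ between $P$ and a window of length $m$. An *anchor* is a special unit of $P$ that is matched letter by letter to its counterpart on some track.

Among any $k+1$ periods of $P$, one is aligned without edits and so contains an anchor. Choose one anchor in the rounds $1,\dots,N_0-1$ and one in the last $N_0$ rounds. All markers lie between these two anchors, and all signals of $P$ lie before them. The anchors in between cut this part of the alignment into *stretches*.

For a stretch, we use the following quantities.

- $j$ is the change of track.
- $p$ is the number of period boundaries of $P$ that it crosses. It crosses $p+j\ge0$ boundaries of $Q$.
- $z$ is the number of letters $\#$, so $z\le(p/G+1)J$.
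- $d$ is the number of deletions.
- $b$ is the number of units of $P$ that have an unmatched letter.

The *gain* of the stretch is $z-d-b$. Its contribution to (5) is at least $2z$ minus its gain.

Distinct fully matched units of $P$ touch disjoint sets of units of $Q$, because each unit contains exactly one $\mathtt a$, at its beginning. A fully matched special unit touches at least two units, unless it is an anchor or a hit. In a stretch, the number of units of $Q$ exceeds that of $P$ by at most $jq+2W(2p+j)$. So if the stretch has $\sigma$ special units and $H$ hits, then
$$\sigma-H-2b\le jq+2W(2p+j).\tag{6}$$

Guards are never hits, so $\sigma-H\ge(p-1)\Lambda/2$. A whole block of guards separates each marker zone from the period boundary on either side. Hence $\sigma-H\ge p\Lambda/4$ if $z>0$, and (6) gives
$$2b\ge p\Lambda/5-j(q+2W)\qquad\text{if }z>0.\tag{7}$$

**Lemma 13.** *The gain of a stretch is at most $-|j|q/4$ if $j\le0$, and at most $8jM$ if $j\ge1$. If $j=1$, the gain is at most $M$. In that case, equality implies that some span fits at the track on which the stretch starts.*

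*Proof.* Let $j\le0$. If $z=0$, the claim is trivial for $j=0$ and follows from (6) for $j<0$. If $z>0$ and $p\ge1$, then (7) gives $b\ge z+|j|q/2$. If $p=0$, then $j=0$, and the two aligned substrings differ only by the letters $\#$. Hence $d\ge z$.

Now let $j\ge1$, and assume that the gain is positive, so that $b<z$. Then (7) gives $p\le7jEG$. Therefore $b<z\le8jM$.

For the rest of the proof let $j=1$, so that $b\le\lambda^{1+o(1)}$. We first bound the number of hits. Define the track of a hit as its period in $Q$ minus its period in $P$.

The counting that proves (6) also applies between an anchor and a hit, or between two hits. Applied between a hit and the two anchors, it shows that the track of the hit differs by at most one from the initial track. Applied to two hits of the same row and column on the same track, $p'$ periods apart, it gives $p'(\Lambda/2-4W)\le2b$. Thus each pair of a row and a column accounts for $\lambda^{o(1)}$ hits, and $H\le\lambda^{2+o(1)}$.

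Since $\sigma\ge(p-1)\Lambda$, inequality (6) now gives
$$p(\Lambda-4W)\le EG\Lambda+\lambda^{2+o(1)}.$$
We have $5WE/\Lambda<1/2$, so $p<(E+1)G$. The stretch therefore contains at most $E+1$ markers, and its gain is at most $M$.

If the gain equals $M$, the stretch contains a span and $b=d=0$. Let $\tau$ be the initial track, and suppose that $p'$ period boundaries lie between the first anchor and the span. At least $p'\Lambda/4$ guards lie in this part, and each touches two or more units of $Q$. At most $4Wp'$ data units lie in it. So the span begins no earlier than its counterpart on track $\tau$.

The same count after the span shows that the following unit begins no later than its counterpart on track $\tau+1$. All letters of the span are matched, except that each $\#$ is substituted. Hence the span fits at $\tau$. ∎

**Lemma 14.** *If there is a match of length $m$, then $\Phi$ is satisfiable.*

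*Proof.* Let $x$ be the number of matched letters $\mathtt !$. In $Q$ these letters are a round apart, while in $P$ they lie within $\lambda^2$ periods. Since $k=|B|\lambda^{o(1)}$, we have $x\le1$.

Let $d_0$ be the number of deletions outside the stretches, and let $\Sigma$ be the total gain. By (5),
$$k\ge(\lambda^2-x)+d_0+2K-\Sigma,$$
that is,
$$\Sigma-d_0+x\ge M+1.\tag{8}$$

Let $j_+$ be the sum of the positive changes of track, and let $j_-$ be the absolute sum of the negative ones. If $j_+>j_-$, then between the two chosen anchors $Q$ is longer than $P$ by at least
$$(j_+-j_-)|B|-N-O(N_0J).$$
The window has length $m$, so this excess must be balanced by deletions outside the stretches. In all cases we obtain $d_0\ge(j_+-j_--1.6)|B|$.

If $j_+\ge2$, it follows that $j_-+d_0/|B|\ge j_+/5$. Lemma 13 then gives $\Sigma-d_0\le8Mj_+-qj_+/20<0$, contradicting (8).

Hence $j_+\le1$. By (8) and Lemma 13, we have $x=1$, one stretch has $j=1$ and gain $M$, and all other stretches have $j=0$. So some span fits at the track $\tau$ of the first anchor.

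At the matched letter $\mathtt !$, the period in $Q$ minus the period in $P$ lies in $(\lambda^2,2\lambda^2]$ modulo $G$. From there to the first anchor, this difference changes by $O((k+N_0J)/|B|+1)=\lambda^{o(1)}$. Thus $\tau\bmod G\in[0,3\lambda^2]$. By Lemma 11 the machine accepts, and by Lemma 9 the formula is satisfiable. ∎

### 7.3 The Lower Bound

**Theorem 3.** *Assume the Formula-SAT hypothesis, and fix an integer $\nu\ge0$ and $\epsilon>0$. No algorithm decides the existence of a match of length $m$ in time $O(n+k^{11/4-\epsilon}\cdot n/m)$. This holds even for an alphabet of size $7$, $k=m^{2/5\pm o(1)}$, and $n=m^{1+\nu/10\pm o(1)}$.*

*Proof.* Given a formula of subexponential size, add $O(1)$ variables so that their number is $(11+\nu)\log\lambda$. Construct $P$, $Q$, and $k$ in time $\lambda^{10+\nu+o(1)}$. By Lemmas 12 and 14, the formula is satisfiable exactly if there is a match of length $m$.

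By (3), the assumed algorithm would decide this in time
$$\lambda^{10+\nu+o(1)}+\lambda^{11+\nu-4\epsilon+o(1)}.$$
There are $\lambda^{11+\nu}$ assignments, so this contradicts the hypothesis. ∎

Theorems 2 and 3 are the two parts of Theorem 1.
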